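\documentclass[12pt]{amsart}
\usepackage{amsmath, amsfonts, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{que}[thm]{Question}
\newtheorem{ex}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Diff}{\mathrm{Diff}}

\begin{document}

\title[Robustly trivial centralizer]{$C^1$ robustly trivial centralizers on all closed manifolds of dimension at least three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every closed connected manifold of dimension at least three carries a nonempty $C^1$ open set of diffeomorphisms with trivial centralizer. Bakker and Fisher had found such sets on the tori of dimension $2$, $3$, and $4$. Our diffeomorphisms are isotopic to the identity and have a Plykin attractor and a Plykin repeller, whose strong stable and strong unstable directions are kept apart by convex integration.
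\end{abstract}

\maketitle

\section{Introduction}

Smale's centralizer problem concerns how often a diffeomorphism has no symmetries besides its own iterates. Let $M$ be a closed, connected, smooth manifold of dimension $n$, and let $1\leq r\leq\infty$. For $f\in\Diff^r(M)$ put
\[ Z(f)=\{g\in\Diff^r(M): gf=fg\}.\]
This centralizer is \emph{trivial} if it equals $\{f^m:m\in\Z\}$, and $\cT^r(M)$ denotes the set of those $f$ for which it is trivial. Unless we say otherwise, $r=1$.

\begin{que}\label{q.smale} $($Smale \cite{Sma2}$)$ Is $\cT^r(M)$ dense in $\Diff^r(M)$? Is it residual? Does it contain an open and dense set?
\end{que}

In high regularity, open and dense sets with trivial centralizer were found by Kopell \cite{Kop} on the circle, by Palis and Yoccoz \cite{PY} in a large class of $C^\infty$ Axiom A diffeomorphisms, and by Fisher \cite{Fis} on basins of codimension-one attractors for $r\geq2$. These proofs rely on linearization or on bounded distortion, and both fail for $r=1$. In that case Bonatti, Crovisier, and Wilkinson \cite{BCW} proved that $\cT^1(M)$ is always residual. With Vago \cite{BCVW} they showed that it never contains an open and dense set, and that $\cT^1(S^1)$ has no interior at all. This left the following question, which goes back to \cite{BCW} and is stated in \cite{BF}.

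\begin{que}\label{q.int} For which $M$ is the interior of $\cT^1(M)$ nonempty?
\end{que}

Bakker and Fisher \cite{BF} showed that the interior is nonempty for $\mathbb{T}^2$, $\mathbb{T}^3$, and $\mathbb{T}^4$, by perturbing hyperbolic automorphisms. Later, Rocha and Varandas \cite{RV} obtained trivial $C^1$ centralizer for a $C^r$ residual set of transitive Anosov diffeomorphisms. For several classes of smooth partially hyperbolic diffeomorphisms related to algebraic ones, the smooth centralizer is now known to be virtually trivial outside rigid cases \cite{DWX,GSXZ,Pet}. These results need special manifolds, and we know of no earlier answer to Question \ref{q.int} on a manifold of dimension at least two that has no Anosov diffeomorphism. We answer it for all manifolds of dimension at least three.

\begin{thm}\label{t.main}
If $M$ is a closed connected manifold of dimension $n\geq 3$, then $\cT^1(M)$ has nonempty interior. The interior contains a $C^\infty$ diffeomorphism isotopic to the identity.
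\end{thm}

The first step in the proof of this Main Theorem, in Section 2, is to attach a number to each symmetry of a one-dimensional hyperbolic attractor: the factor by which it scales the transverse measure of the stable foliation. This number takes the place of the algebraic description of the centralizer in \cite{BF}.

The second step, in Sections 3 and 4, is a $C^1$ open criterion for trivial centralizer. Two bends in strong leaves, together with local accessibility, force a symmetry to agree with an iterate of $f$ on a small ball. A trapping region for the action of $Df$ on tangent lines, which we call a barrier, then spreads the agreement over $M$. Several ideas here are borrowed. We single out a fixed point by its eigenvalues as in \cite{BF}, and our comparison of arcs along an invariant ray resembles the comparison of gaps in \cite{Fis}. Accessibility is applied to centralizers in \cite{Bur,DWX}, and its persistence is shown by a degree argument as in \cite{DW}. Barriers are a projective analogue of Ma\~n\'e's quasi-Anosov condition \cite{Man}.

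The third step, in Section 5, is to construct a barrier on an arbitrary manifold. For a generic gradient-like flow, only finitely many orbits stand in the way. We show that for a suitable flow they carry no homotopy obstruction, and we remove them by Gromov's convex integration \cite{Gro}.

In Section 6 we replace the sink and the source by a Plykin attractor and a Plykin repeller and finish the proof. Section 7 discusses the reach and the limits of the method.

\subsection{Open questions}

After Theorem \ref{t.main} and \cite{BCVW,BF}, the only cases of Question \ref{q.int} that remain are the surfaces other than $\mathbb{T}^2$. We do not settle these, and Example \ref{e.surface} shows that our construction meets a real obstruction there.

\begin{que} Is $\mathbb{T}^2$ the only closed surface for which $\cT^1(M)$ has nonempty interior?
\end{que}

Our construction begins with a flow, so it reaches only one isotopy class.

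\begin{que} If $n\geq3$, does the interior of $\cT^1(M)$ meet every isotopy class?
\end{que}

\section{Centralizers and One-Dimensional Attractors}

From here through Section 6 we assume $n\geq3$. Let $\PP M$ be the bundle of lines in $TM$, and let $\hat f$ be the homeomorphism of $\PP M$ induced by $Df$. We identify a subbundle of $TM$ with the set of lines that it contains.

A \emph{thin attractor} of $f\in\Diff^1(M)$ is a topologically mixing hyperbolic attractor $\Lambda$ of topological dimension one, with one-dimensional unstable bundle, such that $T_\Lambda M$ has a dominated splitting whose most contracted summand $E$ is a line bundle. We use the following standard facts (see \cite{HPS,KH,Shu}).

\begin{itemize}
\item The stable manifolds form a codimension-one foliation $\cW^s$ of the basin $W^s(\Lambda)$, with $C^1$ leaves and continuous tangent bundle. If $p\in\Lambda$ is fixed, then $W^s(p)$ is dense in the basin and $W^u(p)$ is dense in $\Lambda$.
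\item At each point $x$ of the basin there is exactly one line $E(x)$ whose forward $\hat f$-orbit approaches $E|_\Lambda$. The line field $E$ is continuous and uniquely integrable. Its integral curves, the \emph{$E$-leaves}, are the strong stable manifolds.
\item A thin attractor persists, up to conjugacy, under $C^1$ perturbations. On compact subsets of the basin, both foliations and their tangent bundles depend continuously on $f$.
\end{itemize}

\begin{thm}\label{t.measure} $($Ruelle and Sullivan \cite{RS}, Bowen and Marcus \cite{BM}$)$
Up to a constant factor, $\cW^s$ has exactly one nonzero, locally finite, holonomy invariant transverse measure $\ell$. It has no atoms and is positive on nondegenerate transverse arcs. There is $\lambda>1$ with $\ell(fI)=\lambda\ell(I)$ for every transverse arc $I$.
\end{thm}

In these references the measure is given on unstable manifolds, and it passes to the other transversals in the basin by holonomy. We call $\ell(I)$ the \emph{length} of $I$. For perturbations of $f$ we normalize $\ell$ by means of the conjugacy on $\Lambda$. The length of a compact transverse arc then depends continuously on the arc and on $f$.

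Let $g\in Z(f)$ satisfy $g(\Lambda)=\Lambda$. Then $g$ preserves $\cW^s$, and it preserves $E$ by the uniqueness of dominated splittings. By Theorem \ref{t.measure} there is $c(g)>0$ with
\[ \ell(gI)=c(g)\ell(I)\]
for all transverse arcs $I$, and $c$ is multiplicative.

An \emph{unstable ray} of a hyperbolic fixed point $q$ is a branch of $W\setminus\{q\}$, where $W$ is a one-dimensional unstable or strong unstable manifold of $q$. We call the ray \emph{transverse} if it lies in $W^s(\Lambda)$ and is everywhere transverse to $\cW^s$.

\begin{lem}\label{l.ray}
Let $g\in Z(f)$ preserve $\Lambda$, a fixed point $q$, and a transverse unstable ray $\sigma$ of $q$. If $c(g)=1$, then $g$ is the identity on $\sigma$.
\end{lem}

\begin{proof}
For $x\in\sigma$, the length of the subarc $(q,x]$ is
\[ \sum_{k\geq0}\lambda^{-2k}\ell\big([f^{-2}x,x]\big)<\infty.\]
This function of $x$ is strictly increasing along $\sigma$ and is invariant under $g$.
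\end{proof}

A \emph{thin repeller} $\Lambda'$ is a thin attractor of $f^{-1}$. We write $\cW^u$, $F$, $\ell'$, $c'$ for the objects on $W^u(\Lambda')$ that correspond to $\cW^s$, $E$, $\ell$, $c$. Stable rays, and their transversality, are defined using $f^{-1}$ and $\cW^u$.

Our thin attractors will come from Plykin's example \cite{Ply}, in the following form (see \cite[Section 17.2]{KH}). The automorphism $\left[\begin{smallmatrix}5&2\\2&1\end{smallmatrix}\right]$ of $\mathbb{T}^2$ has expanding eigenvalue $\lambda_0=3+2\sqrt2$ and fixes the four fixed points of $-I$. Perform the derived-from-Anosov deformation at these four points, along stable lines and symmetrically under $-I$. Do this so that near each of them the map becomes $\zeta\mapsto\lambda_0\zeta$, where $\zeta$ is a complex coordinate in which the stable lines are $\mathrm{Re}\,\zeta=\mathrm{const}$. The map descends to the sphere $\mathbb{T}^2/\pm I$, with $\zeta^2$ as coordinate at the branch points. Send one branch point to infinity, and let $u$ be a positive multiple of $\zeta^{-2}$ near it. With $\kappa=\lambda_0^{-2}$ we obtain a $C^\infty$ diffeomorphism $P$ of $\C$ with the following properties.

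\begin{itemize}
\item $P$ has three fixed sources. Their complement is the basin of a mixing one-dimensional hyperbolic attractor $\Lambda_0$, which contains a fixed point and has a smooth stable foliation.
\item For $|u|\geq1$ we have $P(u)=\kappa u$, and the stable leaves there are locally the level curves of $\mathrm{Re}\,u^{-1/2}$.
\end{itemize}

The group of diffeomorphisms of a disc that are the identity near its boundary is connected \cite{Sma1}. So there is a smooth isotopy $P_s$ from $P_0(u)=\kappa u$ to $P_1=P$ with $P_s(u)=\kappa u$ for $|u|\geq1$. We fix a number $\mu$ with
\begin{equation}\label{e.mu}
0<\mu<\min_{s,u}\|(D_uP_s)^{-1}\|^{-1}\leq\kappa.
\end{equation}

\section{$C^1$ Neighbourhoods of Marked Diffeomorphisms}

We now describe the open set. We will need the following form of the filtration theorem (see \cite{Con} and \cite[Theorem 2.3]{Shu}). Given a finite family of invariant sets, call a subfamily \emph{terminal} if no orbit runs from a member of it to a nonmember.

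\begin{thm}\label{t.filt}
Let $h$ be a homeomorphism of a closed manifold. Let $K_1,\dots,K_m$ be disjoint compact invariant sets, without cycles, such that each $\alpha$-limit set and each $\omega$-limit set lies in one of them. Then their union contains the chain recurrent set. For every terminal subfamily, the union of the unstable sets of its members is compact and has arbitrarily small open neighbourhoods $T$ with $h(\overline T)\subset T$.
\end{thm}

Suppose that $f$ has a thin attractor $\Lambda$ and a thin repeller $\Lambda'$. A \emph{barrier} is an open set $\cC\subset\PP M$ such that
\[ \hat f(\overline{\cC})\subset\cC,\qquad F|_{\Lambda'}\subset\cC,\qquad E|_\Lambda\cap\overline{\cC}=\emptyset.\]

Let a compact $C^1$ arc in $W^s(\Lambda)$ be divided into two subarcs $I$ and $J$. We call $(I,J)$ a \emph{hook} for $\cW^s$ if
\begin{itemize}
\item $I$ is transverse to $\cW^s$,
\item $J$ lies in the interior of a foliation box whose transversal has length less than $\ell(I)$, and
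\item at two of its interior points, $J$ crosses the plaques of the box transversally in opposite directions.
\end{itemize}
Then $J$ is tangent to $\cW^s$ at some interior point. A transverse subarc of $J$ meets each plaque at most once, so it is shorter than $I$. Hooks for $\cW^u$ are defined in the same way with $\ell'$.

A point of $W^s(\Lambda)\cap W^u(\Lambda')$ is \emph{regular} if at that point $E$ is transverse to $\cW^u$ and $F$ is transverse to $\cW^s$. A regular point $a$ is \emph{accessible} if the following holds. On some ball of regular points about $a$ there are continuous vector fields $Y_1,\dots,Y_k$, each spanning $E$ or $F$, and there are continuous functions $t_1,\dots,t_k$ on the closed $n$-disc, such that the composition of local flows
\begin{equation}\label{e.acc}
s\mapsto Y_k^{t_k(s)}\circ\dots\circ Y_1^{t_1(s)}(a)
\end{equation}
is defined, omits $a$ on the boundary of the disc, and has nonzero degree at $a$. In that case every point near $a$ is joined to $a$ by a path of regular points made of finitely many arcs of $E$-leaves and $F$-leaves.

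We say that $f\in\Diff^1(M)$ is \emph{marked} if it satisfies the following conditions.
\begin{itemize}
\item[(H1)] $f$ is Axiom A without cycles. Its basic sets are a thin attractor $\Lambda$, a thin repeller $\Lambda'$, and finitely many fixed points of saddle type, which we call the saddles.
\item[(H2)] $f$ has a barrier.
\item[(H3)] Whenever the stable or the unstable manifold of a saddle is one-dimensional, its two rays are transverse.
\item[(H4)] There are fixed points $p\in\Lambda$ and $p'\in\Lambda'$ as follows. The two rays $\gamma_+$, $\gamma_-$ of the $E$-leaf of $p$ are $f$-invariant and lie in $W^u(\Lambda')$. The ray $\gamma_-$ is transverse, and so is one ray $\gamma'$ of the $F$-leaf of $p'$.
\item[(H5)] For some $x\in\gamma_+$, the subarc $[f(x),x]$ is divided into a hook $(I,J)$ for $\cW^u$, with $f(x)\in I$.
\item[(H6)] There are accessible points $a\in\gamma_-$ and $a'\in\gamma'$. The $F$-leaf of $a$ contains a hook for $\cW^s$ whose two arcs meet at $a$.
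\item[(H7)] $\det D_qf\neq\det D_pf$ for every fixed point $q\neq p$.
\end{itemize}

\begin{lem}\label{l.open}
Conditions {\rm (H1)--(H6)} define an open subset of $\Diff^1(M)$, and so do conditions {\rm (H1)--(H7)}.
\end{lem}

\begin{proof}
Condition (H1) persists by the $\Omega$-stability theorem and the persistence of dominated splittings. The finitely many fixed points move continuously, so (H7) persists. The sets $E|_\Lambda$ and $F|_{\Lambda'}$ also move continuously, so a barrier for $f$ is a barrier for all nearby maps. Conditions (H3) and (H4) need only be checked on compact fundamental arcs of finitely many rays, and these arcs vary continuously in the $C^1$ topology. Hooks persist because leaves, tangent planes, and lengths vary continuously.

For the rest of (H6), take points near $a$ and $a'$ on the perturbed rays, and take vector fields $C^0$ close to the $Y_i$ that span the perturbed line fields. The solutions of a uniquely integrable continuous vector field depend continuously on the field and on the initial point. So the map \eqref{e.acc} changes by a uniformly small amount, and its degree is unchanged.
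\end{proof}

\section{Centralizers of Marked Diffeomorphisms}

In this section $f$ is marked. Each $g\in Z(f)$ permutes the basic sets, so it preserves the only attractor $\Lambda$ and the only repeller $\Lambda'$ among them. Thus $c(g)$ and $c'(g)$ are defined. We say that $g$ fixes a regular point $x$ \emph{positively} if $g(x)=x$ and $D_xg$ preserves each side of $T_x\cW^s$ and each side of $T_x\cW^u$. The two hooks give a normalization.

\begin{lem}\label{l.normal}
For each $g\in Z(f)$ there is $m\in\Z$ such that $h=f^{-m}g$ satisfies $c(h)=c'(h)=1$ and fixes $a$ positively.
\end{lem}

\begin{proof}
By (H7) we have $g(p)=p$, so $g$ preserves the $E$-leaf of $p$. The ray $\gamma_+$ is somewhere tangent to $\cW^u$ and $\gamma_-$ is not. Hence $g$ preserves each of them.

Remove from $\gamma_+$ its points of tangency with $\cW^u$, and consider the components of what is left. Call a component a \emph{record} if it is longer than each component nearer to $p$. Since $g$ preserves the order on $\gamma_+$ and scales all lengths by $c'(g)$, it permutes the records.

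Let $(I,J)$ be the hook in (H5), and let $I_0$ be the component containing $I$. It lies in $f(J)\cup I\cup J$, so its length is finite. The components $f^k(I_0)$ are distinct, and as $k$ increases they become shorter and nearer to $p$. Any other component lies in some $f^k(J)$, so it is shorter than $f^k(I_0)$ and farther from $p$. The records are therefore exactly the arcs $f^k(I_0)$, and $g(I_0)=f^m(I_0)$ for some $m$. Then $h=f^{-m}g$ has $c'(h)=1$. By Lemma \ref{l.ray} applied to $f^{-1}$, the map $h$ is the identity on $\gamma_-$. In particular it fixes $a$ and preserves the sides of $T_a\cW^u$.

Now consider the two maximal arcs of the $F$-leaf of $a$ that start at $a$, lie in $W^s(\Lambda)$, and are transverse to $\cW^s$. By the hook in (H6), their lengths satisfy $0<L_1<L_2\leq\infty$. If $h$ exchanged these arcs, then $L_2=c(h)L_1$ and $L_1=c(h)L_2$, which forces $L_1=L_2$. So $h$ preserves each arc. Hence it preserves the sides of $T_a\cW^s$, and $L_1=c(h)L_1$ gives $c(h)=1$.
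\end{proof}

Accessibility turns one fixed point into an open set of fixed points.

\begin{lem}\label{l.ball}
Suppose that $g\in Z(f)$ has $c(g)=c'(g)=1$ and fixes an accessible point positively. Then $g$ is the identity near that point.
\end{lem}

\begin{proof}
Let $g$ fix $x$ positively, and let $[x,y]$ be an arc of an $F$-leaf consisting of regular points. Its image $[x,g(y)]$ lies in the same leaf and on the same side of $x$. Both arcs are transverse to $\cW^s$ and they have the same length, so $g(y)=y$. The same holds at every point of the arc, and by continuity all of these points are fixed positively. The argument for arcs of $E$-leaves is the same, with $\ell'$ in place of $\ell$. Paths made of such arcs reach a whole neighbourhood of an accessible point.
\end{proof}

Let $A$ be the union of $\Lambda$ and the one-dimensional unstable manifolds of saddles. Let $A'$ be the union of $\Lambda'$ and the one-dimensional stable manifolds of saddles. By (H3) and Theorem \ref{t.filt}, $A$ is compact and has arbitrarily small forward invariant neighbourhoods. The same holds for $A'$ and $f^{-1}$. The barrier gives the following continuation principle.

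\begin{lem}\label{l.cont}
If $g\in Z(f)$ is the identity on $A\cup A'$, near $a$, and near $a'$, then $g$ is the identity.
\end{lem}

\begin{proof}
Fix a Riemannian metric. For distinct nearby points $x,y$, let $\langle x,y\rangle\in\PP M$ be the line spanned by $\exp_x^{-1}y$. As $f$ is $C^1$, the distance from $\langle fx,fy\rangle$ to $\hat f\langle x,y\rangle$ tends to zero uniformly with $d(x,y)$. So there is $\epsilon>0$ such that
\begin{equation}\label{e.secant}
0<d(x,y)<\epsilon\ \text{ and }\ \langle x,y\rangle\in\overline{\cC}\quad\Longrightarrow\quad\langle fx,fy\rangle\in\cC.
\end{equation}
Write $s(y)=\langle y,gy\rangle$ whenever $0<d(y,gy)<\epsilon$.

We first locate $s$ near $p$. Take a flow box $B_1$ for $E$ about $p$, so small that no secant of a plaque belongs to $\overline{\cC}$. Take a smaller flow box $B_0$ about $p$ with $g(B_0)\subset B_1$. For large $k$ the point $f^k(a)$ lies on the plaque of $p$ in $B_0$, and $g$ is the identity near $f^k(a)$. Hence every nearby plaque of $B_0$ contains a fixed point of $g$, and $g$ maps it into the plaque of $B_1$ that contains it. Thus $s(y)\notin\overline{\cC}$ for all $y$ near $p$ at which $s$ is defined. In the same way, $s(y)\in\cC$ for all $y$ near $p'$ at which $s$ is defined.

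Next we show that no nonempty open set $U$ satisfies
\begin{equation}\label{e.U}
0<d(f^ky,gf^ky)<\epsilon\quad\text{for all }y\in U\text{ and }k\in\Z.
\end{equation}
By (H1) the basins of $\Lambda$ and $\Lambda'$ are dense in $M$, and hence so are $W^s(p)$ and $W^u(p')$. If $y\in U\cap W^u(p')$, then $s(f^{-k}y)\in\cC$ for large $k$, so $s(y)\in\cC$ by \eqref{e.secant}. By density, $s(U)\subset\overline{\cC}$. Then \eqref{e.secant} gives $s(f^ky)\in\cC$ for all $y\in U$ and $k\geq1$. For $y\in U\cap W^s(p)$ this contradicts the previous paragraph.

Finally let $G=W^s(A)\cap W^u(A')$, which is open. Its complement consists of $\Lambda$, $\Lambda'$, and finitely many stable and unstable manifolds of codimension at least two. This is a countable union of compact sets of dimension at most $n-2$, so $G$ is dense and connected \cite[Chapters III and IV]{HW}.

Choose a forward invariant neighbourhood of $A$ and a backward invariant neighbourhood of $A'$ on which $d(y,gy)<\epsilon$. Let $x\in G$ be fixed by $g$. Then $g$ fixes the whole orbit of $x$, and this orbit enters the first neighbourhood in the future and the second in the past. By continuity at the finitely many remaining times, all $y$ near $x$ satisfy $d(f^ky,gf^ky)<\epsilon$ for every $k\in\Z$. Those $y$ near $x$ that $g$ moves form an open set satisfying \eqref{e.U}, so there are none. Thus the fixed points of $g$ form an open and closed subset of $G$. It contains $a$, so it is all of $G$.
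\end{proof}

\begin{thm}\label{t.rigid}
Every marked diffeomorphism has trivial centralizer.
\end{thm}

\begin{proof}
Let $g\in Z(f)$, and let $h=f^{-m}g$ be given by Lemma \ref{l.normal}. By Lemma \ref{l.ball}, $h$ is the identity near $a$. Some power $h^k$, $k\geq1$, fixes every fixed point of $f$ and preserves the rays in (H3), the ray $\gamma'$, and the rays of $W^u(p)$ and $W^s(p')$. All these rays are transverse, so $h^k$ fixes them pointwise by Lemma \ref{l.ray}. Since $W^u(p)$ is dense in $\Lambda$ and $W^s(p')$ is dense in $\Lambda'$, the map $h^k$ is the identity on $A\cup A'$. It also fixes $a'$, so $h^{2k}$ fixes $a'$ positively. Lemmas \ref{l.ball} and \ref{l.cont} now give $h^{2k}=\mathrm{id}$.

Near a fixed point, a $C^1$ diffeomorphism of finite order is conjugate to its derivative, by averaging a chart. So the closed set $\{x:h(x)=x,\ D_xh=I\}$ is also open. It contains $a$. Hence $h=\mathrm{id}$ and $g=f^m$.
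\end{proof}

\section{Construction of Barriers}

Let $f$ be Axiom A without cycles, and choose a nontrivial dominated splitting $T_KM=E_K\oplus F_K$ over each basic set $K$, with $E_K$ the more contracted summand. Let $\cE_K\subset\PP M$ be the set of lines whose forward orbit approaches $E_K$. Let $\cF_K$ be the set of lines whose backward orbit approaches $F_K$. Put $\cE=\bigcup_K\cE_K$ and $\cF=\bigcup_K\cF_K$. We say that $f$ is \emph{separated} if $\cE\cap\cF=\emptyset$.

\begin{lem}\label{l.barrier}
Let $\cI$ be a terminal family of basic sets such that $\cF_K\cap\cE_L=\emptyset$ for all $K,L\in\cI$. Then there is an open set $\cC\subset\PP M$ with $\hat f(\overline\cC)\subset\cC$ such that $F_K\subset\cC$ and $E_K\cap\overline\cC=\emptyset$ for all $K\in\cI$. Moreover $\bigcup_{K\in\cI}\cE_K$ is closed in the part of $\PP M$ over the open set $\bigcup_{K\in\cI}W^s(K)$.
\end{lem}

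\begin{proof}
Over a basic set $K$, domination makes $(F_K,E_K)$ an attractor-repeller pair for $\hat f$. A limit set of $\hat f$ lies over a single $K$ and is internally chain transitive, so it lies in $E_K$ or in $F_K$. Since $f$ has no cycles, a cycle among the sets $E_K$ and $F_K$ would lie over a single basic set, which domination forbids. So Theorem \ref{t.filt} applies to $\hat f$ and these sets. By hypothesis the family $\{F_K:K\in\cI\}$ is terminal. Let $\cC$ be a neighbourhood given by that theorem whose closure misses all the other sets. Over $\bigcup_{K\in\cI}W^s(K)$, the complement of $\bigcup_{K\in\cI}\cE_K$ is then the open set $\bigcup_{k\geq0}\hat f^{-k}(\cC)$.
\end{proof}

Our aim in this section is a separated diffeomorphism with one sink and one source. We start with a flow. Take a self-indexing Morse function $H$ on $M$ with a single minimum $\omega$ and a single maximum $\alpha$, and put $N_j=H^{-1}(j+\frac12)$. Take a smooth vector field $X$ with $XH<0$ away from the critical points, linear and diagonal in a Morse chart at each of them, and with distinct eigenvalues at each saddle. Then $\dim W^u(q)=\mathrm{ind}\,q$. We choose the eigenvalues so that the time-one map near $\omega$, and its inverse near $\alpha$, are both given by
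\begin{equation}\label{e.linear}
(u,w,z)\mapsto(\kappa u,\kappa w,\mu z),\qquad (u,w,z)\in\C\times\R^{n-3}\times\R.
\end{equation}
If $n\geq4$, we include a cancelling pair $q_1,q_2$ of indices $1$ and $2$. Thus the circle $S=W^u(q_2)\cap N_1$ meets $W^s(q_1)$ once, transversally, and meets the stable manifold of no other saddle. For these constructions see \cite{Mil}.

Put $k(\omega)=1$, $k(\alpha)=n-1$, and $k(q)=\mathrm{ind}\,q$ for the saddles. Let $E_q$ be spanned by the $k(q)$ most contracted eigendirections at $q$, and let $F_q$ be spanned by the others. For the time-one map, $\cE_q$ is a smooth flow-invariant bundle over $W^s(q)$, equal to the constant space $E_q$ along the local stable manifold in the chart. The same holds for $\cF_q$ over $W^u(q)$.

Let $U$ be the union of the stable manifolds of the critical points of index at most $1$. Let $U'$ be the union of the unstable manifolds of those of index at least $n-1$. Over $U$ the set $\cE$ is a line field $E$, and over $U'$ the set $\cF$ is a line field $F$.

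\begin{lem}\label{l.flow}
We can choose $X$ so that stable and unstable manifolds meet transversally and the following hold.
\begin{enumerate}
\item $\cF_{q'}\cap\cE_q=\emptyset$ unless $(q',q)=(\alpha,\omega)$. The manifolds $\cF_\alpha$ and $\cE_\omega$ meet transversally, and never at a line spanned by $X$. The line fields $E$ and $F$ are continuous.
\item The unstable rays of the saddles of index $1$, and the two strong unstable rays of $\alpha$, converge to $\omega$ and have $u\neq0$ in its chart. The same holds for $-X$.
\item If $n=3$, then $E$ and $F$ are orientable.
\item If $n\geq4$, trivialize the plane bundle $TM/\cF_{q_2}$ over $W^u(q_2)$. Then the loop $S\to\R\PP^1$ defined by $E$ has degree $\pm1$.
\end{enumerate}
\end{lem}

\begin{proof}
The flow identifies the union of the orbits through $N_j$ with $N_j\times\R$. The maps $(y,t)\mapsto(\psi(y),t+\tau(y))$, with $\psi$ isotopic to the identity, commute with the flow. So they act on flow-invariant sets of lines, that is, on subsets of the $(2n-2)$-manifold $\PP M|_{N_j}$. We call these maps \emph{moves}. In a collar just below $N_j$, we may add to $X$ a field tangent to the levels of $H$ and multiply it by a positive function. In this way we can prescribe the passage map through the collar and, up to an additive constant, the passage time. Hence we can apply any move to the sets $W^s(q)$ and $\cE_q$ over $N_j$ while keeping the sets $W^u(q')$ and $\cF_{q'}$ over $N_j$ fixed. We do this for $j=0,\dots,n-1$ in turn. At stage $j$ we treat the critical points $q'$ of index $j+1$. Later stages do not affect the orbits that descend from them.

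\emph{General position.} A move preserves the section $[X]$ of $\PP M|_{N_j}$. The $1$-jet along $N_j$ of a flow-invariant vector field is arbitrary at a given point. So moves are infinitesimally transitive on $[X]$ and on its complement, and by compactness of $N_j$ a finite-dimensional family of moves suffices for this. By the parametric transversality theorem, a generic small move gives transversality in each of these two strata.

Over $N_j$ we have
\[ \dim\cF_{q'}=j+n-k(q')-1,\qquad \dim\cE_q=n-2-\mathrm{ind}\,q+k(q).\]
These numbers equal $n-2$ for saddles, and $n-1$ for $q'=\alpha$ or $q=\omega$. Unless $(q',q)=(\alpha,\omega)$ their sum is less than $2n-2$, so there is no intersection off $[X]$. In the chart at $q$ we have $X(x)\in E_q$ exactly when $x\in E_q$. So $\cE_q\cap[X]$ has dimension at most $k(q)-1$, and likewise $\cF_{q'}\cap[X]$ has dimension at most $n-k(q')-1$. Since $k(q)\leq k(q')$, the sum is less than $n-1$. Hence there is no intersection on $[X]$ for any pair.

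A generic move also makes stable and unstable manifolds transverse. Each ray in (2) meets $N_j$ in at most one point, which only has to avoid submanifolds of positive codimension, so (2) is generic as well. By Lemma \ref{l.barrier}, $E$ has closed graph once stage $0$ is complete, and so it is continuous. The same argument for $-X$ applies to $F$ at the end. Conditions (3) and (4) need large moves, which we make between two generic moves of the same stage. What they achieve persists under small moves.

\emph{Orientability.} Orient $E$ on $W^s(\omega)$. For $q$ of index $1$, the field $E$ is transverse to the hyperplane bundle $\cF_q$ along $W^u(q)$, and this bundle contains $X$. Thus $E$ is orientable along the loop $W^u(q)\cup\{\omega\}$ exactly when it points to the same side of $\cF_q$ at the two points of $W^u(q)\cap N_0$. Since $\dim N_0\geq2$, a move that rotates a small ball about one of these points through the angle $\pi$ reverses the side there. So at stage $0$ we may decide along which of these loops $E$ is orientable. The loops generate $\pi_1(U)$.

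If $n=3$, we make $E$ orientable along all of them, and we treat $F$ in the same way at the last stage. This gives (3). If $n\geq4$, we make $E$ nonorientable along the loop of $q_1$. That loop is homotopic to $S$ in $U$, so $E$ is nonorientable along $S$.

\emph{The degree.} Let $n\geq4$ and $j=1$. The bundle $\cF_{q_2}$ contains $TW^u(q_2)$ because $n-2\geq2$. The stable eigendirections at $q_2$ give a framing
\[ TN_1|_S/TS=(TM/TW^u(q_2))|_S=S\times\R^2\times\R^{n-4},\]
in which $\cF_{q_2}$ becomes $0\times\R^{n-4}$. After a generic move, $E$ defines a loop $e:S\to\R\PP^{n-3}$ along which the tautological bundle is nonorientable.

If $n\geq5$, then $e$ is homotopic to a loop that runs once around the projective line of $\R^2\times0$. Lift this homotopy to a homotopy of maps $S\to SO(n-2)$ starting at the identity, approximate it by a smooth one, and use it to rotate a tubular neighbourhood of $S$. This move gives (4).

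If $n=4$, then $e:S\to\R\PP^1$ has odd degree. Near a point of $S\cap W^s(\omega)$, the projection of $E$ to $TN_1$ along $X$ is a smooth line field, which we regard as vertical in a flow box. Add a curl to $S$ in this box by a first Reidemeister move. This is an isotopy after which $S$ is again nowhere vertical. It changes the vertical framing by one full turn, of either sign, relative to the framing carried along by the isotopy. So it changes the degree of $e$ by $\pm2$, and finitely many curls give (4).
\end{proof}

Fix such an $X$ and let $N=N_{n-2}$. This level is connected, because it bounds a ball with $1$-handles attached and $n\geq3$. Over $N$, the set $\cF$ is the continuous line field $F$. By Lemma \ref{l.barrier} the set $\cE$ is closed over $N$, and its fibres are linear subspaces of dimension at most $n-2$. By Lemma \ref{l.flow}(1) the compact set
\[ \Theta=\{x\in N:F(x)\in\cE\}\]
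is finite and lies in $W^s(\omega)$. It contains none of the four points at which the strong rays of $\omega$ and $\alpha$ cross $N$, because along those rays one of $E$ and $F$ is spanned by $X$.

We first remove $\Theta$ up to homotopy. For $n\geq4$ the idea comes from the theory of defects in nematic media (see \cite{Mer}), where a line defect around which a line field makes a half turn can absorb point defects.

\begin{lem}\label{l.formal}
The section $F$ of $\PP M|_N$ is homotopic to a section disjoint from $\cE$. The homotopy can be taken constant near the four points of the strong rays.
\end{lem}

\begin{proof}
Suppose that $n=3$, so that $\cE=E$ over $N$. Since $\chi(M)=0$, there is a nowhere zero vector field on $M$. The two sides of $N$ retract onto graphs and $S^2$ is simply connected. So the orientable fields $E$ and $F$ are each homotopic to that vector field on their own side, and $F$ is homotopic to $E$ over $N$. The plane bundle $TM/E$ has a nowhere zero section on the lower side, again because that side retracts onto a graph. Tilting $E$ in the direction of this section moves it off itself.

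Suppose that $n\geq4$. By transversality, the unstable manifolds of the points of index $3,\dots,n-2$ do not cover $W^s(q_2)\setminus\{q_2\}$, so there is $b\in N\cap W^s(q_2)$. Near $q_2$, every point off the local stable manifold belongs to $U$. As such a point approaches that manifold, $E$ approaches the constant plane $E_{q_2}$, because $\cE$ is closed. A small loop that links the local stable manifold once is homotopic, near $q_2$ and off that manifold, to a circle about $q_2$ in $W^u(q_2)$. By Lemma \ref{l.flow}(4), the projection of $E$ to $E_{q_2}$ has degree $\pm1$ along the loop.

We carry this picture to $b$ by the flow. We obtain a small closed ball $D\subset N$ about $b$ such that $\Sigma=D\setminus U$ is an unknotted $(n-3)$-disc, and a trivialization $TM|_D=D\times\C\times\R^{n-2}$ in which $\cE=\C\times0$ over $\Sigma$. At each point of $D\setminus\Sigma$, change the trivialization by the small rotation that takes $E$ to its projection in $\C\times0$. These rotations extend continuously by the identity over $\Sigma$. Now $E\subset\C\times0$, and $E$ is given by an angle $\vartheta:D\setminus\Sigma\to\R/\pi\Z$ that has degree $\pm1$ on a meridian of $\Sigma$.

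The set $N\cap U$ is connected, since its complement in $N$ has codimension at least two. So an isotopy with compact support in $N\cap U$ carries $\Theta$ into the interior of $D$. Lift it to an isotopy of the bundle $TM|_N$ that preserves $E$ and is the identity outside the support, and apply the lift to $F$. After this homotopy, $F$ meets $\cE$ only over the interior of $D$.

Over $D$ let $F$ be spanned by $(v,v')$, with $v\in\C$ and $v'\in\R^{n-2}$. After a small perturbation, $v'$ is smooth and $\Gamma=\{v'=0\}$ is a compact $1$-manifold with $\partial\Gamma=\Gamma\cap\partial D$. We may also assume that $\Gamma$ misses $\Sigma$, since $\dim\Sigma<n-2$. Then $F$ meets $\cE$ exactly at the zeros of
\[ \theta=\arg v-\vartheta:\Gamma\to\R/\pi\Z,\]
and $\theta\neq0$ on $\partial\Gamma$. On each component of $\Gamma$, count with signs the passages of $\theta$ through $0$.

Let $\psi$ be the end of an isotopy, supported in the interior of $D$, that pushes a short arc of one component across $\Sigma$ and fixes the rest of $\Gamma$. Thus $\psi$ adds a meridian to that component, and we may give the meridian either orientation. Replacing $(v,v')$ by $(v,v')\circ\psi^{-1}$ leaves the winding of $\arg v$ along the component unchanged and changes that of $\vartheta$ by $\pm\pi$. So it changes the count by $\pm1$. Repeating this, we make every count zero. There is then a continuous function $\tau:\Gamma\to\R$, vanishing on $\partial\Gamma$, such that $\theta+\tau$ is nowhere zero in $\R/\pi\Z$. Extend $\tau$ to $D$ with $\tau=0$ on $\partial D$. The homotopy $(e^{it\tau}v,v')$, $0\leq t\leq1$, ends at a section disjoint from $\cE$.

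For either range of $n$, let $F_t$ be the whole homotopy, with $F_0=F$, and let $x$ be one of the four points. It lies in $W^s(\omega)$, and the path $F_t(x)$ has both ends different from $E(x)$. The fibre of $\PP M$ has dimension at least two, so after a small perturbation of the homotopy the path avoids $E(x)$. Then $F_t(y)\notin\cE$ for all $t$ and all $y$ in a neighbourhood of $x$. Replace $F_t(y)$ by $F_{t\chi(y)}(y)$, where $\chi:N\to[0,1]$ vanishes near $x$ and equals $1$ outside that neighbourhood.
\end{proof}

To pass from a homotopy to a diffeomorphism we use the basic lemma of convex integration. The version below is a special case of \cite[Proposition 3.1]{MDN}.

\begin{thm}\label{t.loops} $($Gromov \cite{Gro}$)$
Let $B\subset\R^n$ be an open ball, and let $\mathcal{O}\subset B\times\R^m$ be an open set whose fibres over $B$ are connected and have convex hull $\R^m$. Suppose that $\mathcal O$ contains the graph of a smooth map $B\to\R^m$ with compact support. Then there is a smooth map $\Upsilon:B\times\R/\Z\to\R^m$ with compact support such that $(x,\Upsilon(x,s))\in\mathcal O$ for all $x,s$, and $\int_0^1\Upsilon(x,s)\,ds=0$ for all $x$.
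\end{thm}

The next lemma is a relative of Gromov's theorem on directed embeddings \cite{Gro} and of the compression theorem \cite{RoS}. Its proof uses Theilli\`ere's corrugation formula \cite{The}.

\begin{lem}\label{l.h}
Let $L$ be a closed $n$-manifold. Let $\cE\subset\PP L$ be a closed set whose fibres are linear subspaces of dimension at most $n-2$. Let $F$ be a continuous line field on $L$ that is homotopic to one disjoint from $\cE$, by a homotopy with compact support in an open set $O$. Then $F\cap\hat\phi(\cE)=\emptyset$ for some finite composition $\phi$ of smooth diffeomorphisms, each isotopic to the identity with support in a ball in $O$. The balls can be taken arbitrarily small.
\end{lem}

\begin{proof}
Let $F_t$ be the homotopy, with $F_0\cap\cE=\emptyset$ and $F_1=F$. Take nonnegative functions $\chi_1,\dots,\chi_m$, supported in small coordinate balls in $O$, whose sum is at most $1$ and equals $1$ on the support of the homotopy. For large $k$, consider in lexicographic order the line fields $x\mapsto F_{t(x)}(x)$ with
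\[ t=(j+\chi_1+\dots+\chi_i)/k,\qquad 0\leq j<k,\quad 0\leq i\leq m.\]
They lead from $F_0$ to $F_1$. Two consecutive ones differ only in a compact part of one ball, and on that ball both are close to one constant direction. We argue by induction, replacing $\cE$ by its image at each step. So we may assume that $F_0=F_1$ outside a compact subset of a ball $B\subset\R\times\R^{n-1}$, and that on $B$ the field $F_i$ is spanned by $(1,b_i(x))$.

Let $\mathcal O$ be the set of $(x,v)\in B\times\R^{n-1}$ such that $(1,b_1(x)-v)$ does not lie in the fibre $\cE_x$. It is open. Each of its fibres is all of $\R^{n-1}$ or the complement of an affine subspace of codimension at least two. It contains the graph of $b_1-b_0$, and hence the graph of a smooth approximation with compact support. Take $\Upsilon$ from Theorem \ref{t.loops}. For large $R$ define
\[ \phi(x)=x+\Big(0,\ \frac1R\int_0^{Rx_1}\Upsilon(x,s)\,ds\Big),\]
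where $x_1$ is the first coordinate of $x$. Since $\Upsilon$ and its derivatives in $x$ have mean zero, we have, uniformly,
\[ \phi(x)=x+O(1/R),\qquad D_x\phi=I+\big(0,\Upsilon(x,Rx_1)\big)\,dx_1+O(1/R).\]
The map $\phi$ has compact support in $B$, preserves each hyperplane $x_1=\mathrm{const}$, and is $C^1$ close to the identity on each of them. So it is a diffeomorphism, and the straight line homotopy to the identity is an isotopy. Moreover
\[ (D_x\phi)^{-1}\big(1,b_1(\phi x)\big)=\big(1,\,b_1(x)-\Upsilon(x,Rx_1)+o(1)\big)\]
uniformly as $R\to\infty$. Over a compact set outside which $\Upsilon$ vanishes, the points $(x,\Upsilon(x,s))$ form a compact subset of $\mathcal O$, so for large $R$ this vector is not in $\cE_x$. Elsewhere in $B$, $\phi$ is the identity and $(x,0)\in\mathcal O$. Outside $B$ we have $F_1=F_0$. Hence $F_1\cap\hat\phi(\cE)=\emptyset$.
\end{proof}

We insert such diffeomorphisms into the dynamics by \emph{regluing}. Let $f$ be Axiom A without cycles. Let $B$ be a closed ball with pairwise disjoint iterates, all of whose orbits run from nonmembers to members of some terminal family of basic sets. Let $\phi$ be supported in the interior of $B$. Then $f\phi^{-1}$ and $\phi f$ have the same limit sets as $f$ and no cycles, so by Theorem \ref{t.filt} they are Axiom A with the same basic sets. On $B$, passing to $f\phi^{-1}$ moves by $\phi$ the objects defined by forward iteration, such as $\cE$ and stable manifolds, and leaves unchanged those defined by backward iteration. Passing to $\phi f$ does the reverse. Off the orbit of $B$ nothing changes.

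\begin{thm}\label{t.sep}
There is a smooth separated diffeomorphism $f_1$ of $M$, isotopic to the identity, whose basic sets are the critical points of $H$ with the splittings $E_q\oplus F_q$. It agrees with the time-one map of $X$ near these points and near the rays in Lemma \ref{l.flow}(2).
\end{thm}

\begin{proof}
The quotient of $N\times\R\subset M$ by the time-one map is $L=N\times\R/\Z$. The set $\cE$, the field $F$, and the homotopy of Lemma \ref{l.formal} extend by the flow and descend to $L$. Let $O$ be the complement of the four circles that come from the strong rays, and take $\phi=\phi_m\circ\dots\circ\phi_1$ from Lemma \ref{l.h}. Lift the supporting balls to balls $B_i\subset N\times\R$, with $B_{i+1}$ more than one time unit upstream of $B_i$. Reglue in $B_1,\dots,B_m$ in turn, each time moving the forward objects by $\phi_i$. Upstream of all the balls, $\cF$ is still $F$ and $\cE$ has become $\hat\phi(\cE)$. So the two sets are disjoint over $N\times\R$. Over the other orbits they are disjoint by Lemma \ref{l.flow}(1). The balls avoid the strong rays, and the other rays in Lemma \ref{l.flow}(2) do not meet $N\times\R$.
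\end{proof}

\section{Proof of Main Theorem}

By Lemma \ref{l.open} and Theorem \ref{t.rigid}, it is enough to find one smooth marked diffeomorphism isotopic to the identity. We first insert the attractor and the repeller.

\begin{lem}\label{l.plykin}
There is a smooth separated diffeomorphism $f_2$, isotopic to the identity, that satisfies {\rm (H1)--(H4)} with $E_\Lambda=E$ and $F_{\Lambda'}=F$. Its ray $\gamma_+$ is also transverse, and $\cW^s$, $\cW^u$, $E$, $F$ are smooth.
\end{lem}

\begin{proof}
Let $f_1$ be given by Theorem \ref{t.sep}, and let $\cC$ be given by Lemma \ref{l.barrier} for the family of all its basic sets. In the chart at $\omega$ put
\[ Q=\{|u|,|w|,|z|\leq r\},\qquad \mathcal K=\{|(\dot u,\dot w)|\leq\eta|\dot z|\}\subset\PP M|_Q,\]
and define $Q'$ and $\mathcal K'$ in the same way at $\alpha$. Take $r$ and $\eta$ so small that $f_1|_Q$ and $f_1^{-1}|_{Q'}$ are given by \eqref{e.linear}, that $\mathcal K\cap\overline\cC=\emptyset$, and that $\mathcal K'\subset\cC$. Let $\rho(w,z)\in[0,1]$ be smooth, equal to $1$ for $|w|,|z|\leq r/2$, and supported in $|w|,|z|<r$. For small $\delta>0$ define
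\[ f_2(u,w,z)=\big(\delta P_{\rho(w,z)}(u/\delta),\ \kappa w,\ \mu z\big)\quad\text{on }Q.\]
Define $f_2^{-1}$ on $Q'$ by the same formula, and let $f_2=f_1$ outside $Q\cup f_1^{-1}(Q')$. This is a smooth diffeomorphism isotopic to $f_1$. The formula differs from \eqref{e.linear} only where $|u|<\delta$.

Every orbit in $Q$ enters $Q_0=Q\cap\{|w|,|z|\leq r/2\}$, where $f_2$ is the product of a rescaled copy of $P$ and a linear contraction. So $\omega$ is replaced by the attractor $\Lambda=\delta\Lambda_0\times\{0\}$ and three saddles with two-dimensional unstable manifolds. By \eqref{e.mu}, $\R\partial_z\oplus\{\dot z=0\}$ is a dominated splitting over these sets, and we take it as $E_K\oplus F_K$. In particular $\Lambda$ is thin. Both $\cW^s$ and $E$ are smooth in $Q_0\cap W^s(\Lambda)$, and hence on the whole basin. The same happens for $f_2^{-1}$ in $Q'$. No cycles are created, so (H1) holds by Theorem \ref{t.filt}.

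We show that $f_2$ is separated. On $Q$ we have
\[ Df_2(\dot u,\dot w,\dot z)=\big(DP_\rho\,\dot u+O(\delta)(|\dot w|+|\dot z|),\ \kappa\dot w,\ \mu\dot z\big).\]
By \eqref{e.mu}, for small $\delta$ the complement of $\mathcal K$ over $Q$ is forward invariant. Hence $\cE\subset\mathcal K$ over $Q$, and likewise $\cF\subset\mathcal K'$ over $Q'$. Suppose that $\xi\in\cE\cap\cF$. If its base orbit stayed in $Q$ for all time, then the orbit of $\xi$ would stay in $\mathcal K$ and could not approach $\{\dot z=0\}$ in the past. For the same reason the base orbit does not stay in $Q'$. The orbit of $\xi$ therefore lies in $\cC$ at its last visit to $Q'$, or in the distant past if it comes from a saddle of $f_1$. It lies outside $\overline\cC$ at its first visit to $Q$, or in the distant future if it goes to a saddle of $f_1$. Between these two times it is an orbit of $\hat f_1$, which contradicts $\hat f_1(\cC)\subset\cC$. So $f_2$ is separated, and Lemma \ref{l.barrier} gives (H2).

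It remains to examine the rays. Each unstable ray in Lemma \ref{l.flow}(2) has a fundamental arc in the interior of $Q_0$, of the form $t\mapsto(\kappa^tu,\kappa^tw,\mu^tz)$ with $u\neq0$. By rotating the coordinate $u$ at the outset, we may assume that $\mathrm{Re}\,u^{-1/2}\neq0$ on these finitely many arcs. Then $\mathrm{Re}\,u^{-1/2}$ has nonzero derivative along them. For small $\delta$ a fixed neighbourhood of these arcs lies in $W^s(\Lambda)$, and there $\cW^s$ is given by the levels of $\mathrm{Re}\,u^{-1/2}$, whatever the value of $\delta$. So the arcs are transverse to $\cW^s$. We arrange the same for the stable rays in $Q'$. For small $\delta$, the rays of the saddles of $f_1$ are unchanged as far as these arcs, so they are transverse.

Now let $u_0$ be any fixed point of $P$. The strong stable manifold of $(\delta u_0,0,0)$ meets $Q$ in the curve $z\mapsto(\delta b(z),0,z)$, where $b$ is determined by
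\[ b(z)=u_0\ \text{ for }|z|\leq r/2,\qquad P_{\rho(0,z)}(b(z))=b(\mu z).\]
The function $b$ is smooth and does not depend on $\delta$. So as $\delta\to0$, the two rays of this manifold converge in the $C^1$ topology to the strong stable rays of $\omega$, as far as the chosen arcs in $Q'$ and slightly beyond. They are therefore transverse for small $\delta$, and each is invariant because $\mu>0$. The same holds for the fixed points in $Q'$. Taking $u_0\in\Lambda_0$ gives (H4) and the transversality of $\gamma_+$. Taking the sources of $P$ gives (H3) for the new saddles, which have one-dimensional stable or unstable manifolds only when $n=3$.
\end{proof}

The remaining conditions are obtained by local changes.

\begin{proof}[Proof of Theorem \ref{t.main}]
Start with $f=f_2$ and put $V=W^s(\Lambda)\cap W^u(\Lambda')$. The map $f$ acts freely and properly discontinuously on $V$. Over $V$ we have $\cE=E$ and $\cF=F$, and these lines are distinct. The rays $\gamma_-$, $\gamma_+$, $\gamma'$ project to three circles in $V/f$. The first two are disjoint, and the third is nowhere tangent to them. So we can choose $a\in\gamma_-$, $a_+\in\gamma_+$, and $a'\in\gamma'$, each lying on only one of the rays.

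We will reglue in small balls near these points, always keeping $E\neq F$. The map then remains separated, so (H1) and (H2) continue to hold. Condition (H3) is unaffected, because its rays do not meet $V$. First we reglue by $C^1$ small diffeomorphisms that fix the three points and have generic derivatives there. This makes the three points regular and keeps the three rays transverse.

Near a regular point there are smooth coordinates $(x,y,v)\in\R\times\R\times\R^{n-2}$, centred at the point, in which
\[ \cW^s=\{x=\mathrm{const}\},\qquad \cW^u=\{y=\mathrm{const}\},\qquad E=\R\partial_y.\]
The field $F$ is then spanned by a vector field $Y=\partial_x+\beta(x,y,v)\cdot\partial_v$.

\emph{Accessibility.} At $a$, move the backward objects by a $C^1$ small diffeomorphism that near $a$ equals
\[ (x,y,v)\mapsto\big(x,\ y,\ v+\epsilon x\,(y,y^2,\dots,y^{n-2})\big).\]
Along $x=0$ this adds $\epsilon(y,\dots,y^{n-2})$ to $\beta$. For $1\leq i\leq n-2$, the $i$-fold bracket of $\partial_y$ with $Y$ at $a$ becomes $\partial_y^i\beta(0)\cdot\partial_v+\epsilon\, i!\,\partial_{v_i}$. These vectors are independent for all but finitely many $\epsilon$. So we may assume that $\partial_y$, $Y$, and their brackets span the tangent space at all points near $a$.

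We now repeat the usual proof of Chow's theorem. The fields $\partial_y$ and $Y$ cannot both be tangent to a submanifold of dimension less than $n$ near $a$. By induction on the rank, there are $Y_1,\dots,Y_n\in\{\partial_y,Y\}$ such that
\[ t\mapsto Y_n^{t_n}\circ\dots\circ Y_1^{t_1}(a)\]
has rank $n$ at some $\bar t$, which can be taken as small as we like. Composing with $Y_1^{-\bar t_1}\circ\dots\circ Y_n^{-\bar t_n}$ gives a local diffeomorphism of the form \eqref{e.acc} that sends $\bar t$ to $a$. So $a$ is accessible, and it stays so under changes that leave the fields near $a$ intact. We do the same at $a'$.

\emph{The hook at $a$.} Let $I$ be a short arc of regular points in the $F$-leaf of $a$, with $a$ as an endpoint. Since $\ell$ has no atoms, there is a small foliation box $B$ for $\cW^s$ about $a$ whose transversal is shorter than $I$. Let $J$ be an arc of the same leaf, inside $B$, that leaves $a$ in the other direction. Take a small coordinate ball $B_1\subset B$ centred at an interior point of $J$. We choose it so that it misses the endpoints of $J$, its orbit misses $I$ and the three rays, and its other iterates miss $B$.

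Let $\phi$ rotate each sphere about the centre of $B_1$ in the $(x,v_1)$-plane, through an angle that is $\pi$ near the centre and $0$ near $\partial B_1$. Move the backward objects by $\phi$. Since $\phi$ preserves $y$, the new $F$ is still tangent to the levels of $y$, and so it differs from $E$. Along $\phi(J)$ the derivative of $x$ takes both signs. Hence $(I,\phi(J))$ is a hook, and (H6) holds.

\emph{The hook on $\gamma_+$.} Divide the transverse arc $[f(a_+),a_+]$ of $\gamma_+$ into $I$ and a short arc $J$ ending at $a_+$. If $J$ is short enough, it lies inside a foliation box for $\cW^u$, consisting of regular points, whose transversal is shorter than $I$. Repeat the last construction at an interior point of $J$, in a ball whose orbit misses $I$, $\gamma_-$, $\gamma'$, and the first hook with its box. This time rotate in the $(y,v_1)$-plane and move the forward objects. The rotation preserves $x$, so the new $E$ is tangent to the levels of $x$ and differs from $F$. This gives (H5), and (H4) still holds.

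We now have a smooth diffeomorphism, isotopic to the identity, that satisfies (H1)--(H6). These conditions are open by Lemma \ref{l.open}, so a small smooth perturbation near $p$ adds (H7). The result is marked. By Lemma \ref{l.open} and Theorem \ref{t.rigid}, it lies in the interior of $\cT^1(M)$.
\end{proof}

\section{Scope and Limitations of the Construction}

Theorem \ref{t.main} covers the tori of dimension $n\geq5$, where the rank of the unit group stops the argument of \cite{BF}. It also covers all spheres of dimension at least three, which have no Anosov diffeomorphisms. The open set contains smooth maps, and a $C^r$ symmetry is in particular a $C^1$ symmetry. So we obtain the following in every regularity.

\begin{cor}
If $M$ is closed and connected and $n\geq3$, then $\cT^r(M)$ has nonempty interior in $\Diff^r(M)$ for every $1\leq r\leq\infty$.
\end{cor}

In \cite{BF} the homeomorphisms commuting with $f$ form a countable group, whose elements are then excluded by means of periodic points. Our examples behave differently.

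\begin{ex}{\rm
Let $f$ satisfy (H1)--(H6) and be constructed as in Section 6. Let $B$ be a small ball of regular points with coordinates $(x,y,v)$, and let $\phi$ be any homeomorphism supported in $B$ that preserves $x$ and $y$. Put $g=f^k\phi f^{-k}$ on $f^k(B)$ for $k\in\Z$, and let $g$ be the identity elsewhere. Since $\phi$ keeps each point on its stable plaque and on its unstable plaque, the displacement of $g$ on $f^k(B)$ tends to zero as $|k|\to\infty$. So $g$ is a homeomorphism that commutes with $f$, and there are uncountably many of these.
}\end{ex}

The hypothesis $n\geq3$ enters Lemma \ref{l.h} through the codimension of $\cE$. This restriction is not an artifact of the proof.

\begin{ex}\label{e.surface}{\rm
Let $f$ be a separated diffeomorphism of a closed surface. Each $E_K$ is a line bundle, so $\cE$ contains exactly one line at each point. The proof of Lemma \ref{l.barrier} is valid in any dimension and shows that $\cE$ is closed. Thus $\cE$ is a continuous line field, and the Euler characteristic is zero. So the conclusion of Theorem \ref{t.sep} fails on every closed surface other than the torus and the Klein bottle. This does not decide whether $\cT^1(M)$ has interior on those surfaces.
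}\end{ex}

\end{document}
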